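\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\reals}{{\mathbb R}}
\newcommand{\round}{{\cal R}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\lqed}{\hfill$\triangle$\par\medskip}
\newcommand{\step}[1]{\par\bigskip\noindent{\bf STEP #1.}}

\title{{\bf Smoothing Compact Group Actions\\ of Small Distortion}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
Near a fixed point, a differentiable action of a compact group is linear
in suitable coordinates. Bochner \cite{bo} found such coordinates by
averaging an arbitrary chart, and Palais \cite{pal} later showed that a
$C^1$ action of a compact Lie group on a compact manifold is conjugate to
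a $C^\infty$ action. Nothing of the kind holds for continuous actions:
Bing \cite{bi} constructed an involution of $S^3$ whose fixed set is a
horned sphere. Between these extremes lie the actions by bilipschitz or
quasiconformal homeomorphisms. A compact group acting effectively in this
way on a connected manifold is a Lie group, by theorems of Repov\v{s} and
\v{S}\v{c}epin \cite{rs} and Martin \cite{ma}. The action itself, however,
can fail to be conjugate to a smooth one (see Section \ref{subsec-large}).

In this paper we show that such a failure requires a definite amount of
distortion. For each $n\geq2$ there is a $K>1$ such that every action of a
compact group on a riemannian $n$-manifold by $K$-quasiconformal
homeomorphisms is conjugate to a smooth action. The number $K$ depends
neither on the group nor on the manifold. On the round sphere the action
is conjugate to an orthogonal one, so the Smith conjecture holds in every
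dimension for periodic maps whose iterates have small dilatation. The
method also characterizes the smoothable actions of compact groups: they
are those which preserve a metric whose small balls are almost euclidean.

Earlier work on this problem concerns dimension three. Heinonen and Semmes
\cite{hs} asked whether a quasiconformal reflection can have a wild fixed
set. Hamilton \cite{ha} announced that it cannot, but we know of no
published proof. Freedman and Starbird \cite{fs} showed that no conjugate
of Bing's involution is Lipschitz or quasiconformal. Pardon \cite{par}
proved that continuous actions of finite groups on $3$-manifolds are
uniform limits of smooth actions, which does not make them conjugate to
smooth actions. The result closest to ours is due to Grillet \cite{gr}:
an action of a finite cyclic group on a closed $3$-manifold by
$(1+\frac1{4000})$-bilipschitz homeomorphisms is conjugate to a smooth
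action. To our knowledge, the existence of such a threshold has remained
open for general compact groups, for quasiconformal actions, and in every
dimension above three. We settle all of these cases, though without a
numerical value for the threshold. We do not settle the three-dimensional
question for large distortion.

Our main tool is Weinstein's method \cite{we} for finding an invariant
submanifold near an almost invariant one. His idea is to average two
linear objects attached to each of the submanifolds in a family: the
gradient of half the squared distance, and the field of projections onto
the normal spaces. The second average is rounded to a field of projections
by the functional calculus. The mean submanifold is the set where this
projection annihilates the first average.

Our actions need not be differentiable, and at first there is no
submanifold to average. We produce one by sending each point to its orbit,
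regarded as a function on the group. Small distortion of the action turns
into flatness of the image, in the sense of Reifenberg \cite{re}, inside a
Hilbert space on which the group acts orthogonally. At each scale, we
apply Weinstein's construction to the planes which approximate the image.
This gives a sequence of invariant smooth manifolds. The nearest point
projections between them are automatically equivariant, and their infinite
composition is the conjugacy.

Several other ingredients are borrowed. The infinite composition is
Reifenberg's, and his theorem was extended to metric spaces, without a
group, by Cheeger and Colding \cite{cc}. Zero sets of projected and
weighted averages are used to fit manifolds to data by Fefferman, Mitter,
and Narayanan \cite{fmn}, and approximation at a single scale in Hilbert
space is treated in \cite{fikln}. For metric spaces we use a version of
Assouad's embedding \cite{as}; the link between flatness and snowflake
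exponents near $1$ appears in the work of David and Toro \cite{dt}.

The results are stated in Section \ref{sec-statements}, where they are
seen to rest on one theorem about invariant flat sets. Section
\ref{sec-embed} contains the estimates which convert actions into flat
sets. Section \ref{sec-main} gives the averaging construction and the
proof of the main theorem, and Section \ref{sec-sphere} deals with
spheres. Section \ref{sec-final} discusses the limits of the results. Two
facts about projections are recalled in an Appendix.

Throughout, actions are jointly continuous, manifolds are second countable
and without boundary, and compact groups carry their Haar probability
measure. Balls $B(x,r)$ are open. The letter $C$ stands for a positive
constant which depends only on $n$ and may change from line to line. The
parameter $\delta$ is always assumed small in terms of $n$.

\section{Distortion and flatness}
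\label{sec-statements}

\subsection{Quasiconformal actions}
For $n\geq 2$, a homeomorphism $f$ between riemannian $n$-manifolds is
{\bf $K$-quasiconformal} if it is locally in $W^{1,n}$ and
$\|Df\|^n\leq K|\det Df|$ almost everywhere. It may reverse orientation.
An $L$-bilipschitz homeomorphism is $L^{2n}$-quasiconformal. We call a
homeomorphism {\bf $\alpha$-bih\"older} if it and its inverse are locally
H\"older continuous with exponent $\alpha$.

An action is {\bf smooth} if each group element acts by a $C^\infty$
diffeomorphism. The smooth actions which we construct preserve a smooth
riemannian metric. On a connected manifold, the Myers--Steenrod theorem
then shows that they factor through jointly smooth actions of Lie groups.

\begin{thm}
\label{thm-main}
For every $n\geq2$ and $0<\alpha<1$ there is a $K>1$ with the following
property. If a compact group $G$ acts on a connected riemannian
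$n$-manifold $M$ by $K$-quasiconformal homeomorphisms, then there is an
$\alpha$-bih\"older homeomorphism $\psi$ of $M$ such that the action
$g\mapsto\psi g\psi^{-1}$ is smooth. Given a positive continuous function
$\eta$ on $M$, one can arrange that $d(\psi(x),x)<\eta(x)$ for all $x$.
\end{thm}

In particular, the action is locally linear, and the components of its
fixed sets are locally flat submanifolds. On the sphere there is a global
statement.

\begin{thm}
\label{thm-sphere}
For every $n\geq2$ and $0<\alpha<1$ there is a $K>1$ such that every
action of a compact group on the round sphere $S^n$ by $K$-quasiconformal
homeomorphisms is conjugate to an orthogonal action by an
$\alpha$-bih\"older homeomorphism.
\end{thm}

\begin{cor}
\label{cor-lip}
Let $M$ be a connected smooth manifold of dimension $n\geq 2$. The
following groups are conjugate, by a homeomorphism of $M$, to groups of
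isometries of a smooth riemannian metric:

{\rm (i)} any group of $(1+\epsilon)$-bilipschitz homeomorphisms, if $M$
is compact and riemannian and $\epsilon=\epsilon(n)$ is small;

{\rm (ii)} any compact group of isometries of a continuous riemannian
metric.
\end{cor}
\pf In (i), the closure of the group is compact by the Arzel\`a--Ascoli
theorem. In (ii), the group acts by $(1+\epsilon)$-bilipschitz maps for
any smooth metric sufficiently close to the given one. Theorem
\ref{thm-main} applies in both cases.\qed

\subsection{Almost euclidean metric spaces}
A ball $B(x,r)$ in a metric space $X$ is {\bf $\epsilon$-euclidean} if
there is a map $\phi:B(x,r)\to\reals^n$ with $\phi(x)=0$ which changes no
distance by more than $\epsilon r$, and whose image comes within
$\epsilon r$ of every point of $B(0,r)$. We call $\phi$ a {\bf chart}; it
need not be continuous. The space $X$ is {\bf locally
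$\epsilon$-euclidean} if it is separable and locally compact, and each
point has a neighborhood $U$ and a radius $r_U>0$ such that $B(x,r)$ is
$\epsilon$-euclidean for all $x\in U$ and $r\leq r_U$.

\begin{thm}
\label{thm-metric}
For every $n$ and $0<\alpha<1$ there is an $\epsilon>0$ with the following
property. If a compact group acts by isometries on a locally
$\epsilon$-euclidean space $X$, then there is an equivariant
$\alpha$-bih\"older homeomorphism from $X$ to a smooth riemannian
$n$-manifold on which the group acts by isometries.
\end{thm}

A smooth action of a compact Lie group preserves a riemannian metric,
which is locally $\epsilon$-euclidean for every $\epsilon$. So an action
of such a group on a connected topological $n$-manifold is smoothable
{\em if and only if} it preserves a compatible locally
$\epsilon(n)$-euclidean metric.

\begin{cor}
Let $X$ be a noncollapsed ${\rm RCD}(\kappa,n)$ space. There is an open
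set $U$, containing all regular points and preserved by all isometries,
on which each compact group of isometries acts smoothly for a suitable
smooth structure. In particular, the isotropy group of a regular point
acts linearly in a topological chart.
\end{cor}
\pf By De Philippis and Gigli \cite{dg}, a small ball in $X$ of almost
euclidean volume has a concentric ball of half the radius which is
Gromov--Hausdorff close to a euclidean one. Together with the
Bishop--Gromov inequality, this shows that the set $U$ where the volume
density exceeds $1-\eta$ is open and locally $\epsilon$-euclidean, for
small $\eta=\eta(n,\epsilon)$. Regular points have density $1$. Now apply
Theorem \ref{thm-metric}, noting that isotropy groups are compact.\qed

\subsection{Flat sets in Hilbert space}
Let $E$ be a subset of a real Hilbert space $H$, and let $x\in E$. An
affine $n$-plane $P$ through $x$ {\bf approximates $E$ in $B(x,r)$ with
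error $e$} if each point of $E\cap B(x,r)$ is within $e$ of a point of
$P$, and each point of $P\cap B(x,r)$ is within $e$ of a point of $E$. If
some plane does so with error $\delta r$, we say that $E$ is {\bf
$\delta$-flat} in $B(x,r)$. The set $E$ is {\bf locally $\delta$-flat} if
it is separable and locally compact, and each of its points has a
neighborhood $U$ in $E$ and a radius $r_U>0$ such that $E$ is
$\delta$-flat in $B(x,r)$ for all $x\in U$ and $r\leq r_U$.

All the results above come from an equivariant form of Reifenberg's
theorem. It is essential that its constants do not depend on the dimension
of $H$.

\begin{thm}
\label{thm-flat}
Let a compact group $G$ act orthogonally on $H$, and let $E\subset H$ be
invariant and locally $\delta$-flat, with $\delta\leq\delta(n)$. Then
there are an invariant smooth $n$-dimensional submanifold $N\subset H$ and
an equivariant $(1-C\delta)$-bih\"older homeomorphism $h:N\to E$.
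\end{thm}

\section{Geometry of equivariant embeddings}
\label{sec-embed}

\subsection{The orbit map}
We use two classical facts. First, $K$-quasiconformal embeddings
normalized at three points of the sphere subconverge to quasiconformal
embeddings, and the dilatation does not increase in the limit
(\cite{va}, \S\S19--21 and 37). Second, a $1$-quasiconformal homeomorphism
of $S^n$ is a M\"obius transformation, and a $1$-quasiconformal embedding
of $\reals^n$ in itself is a similarity (see \cite{ge}).

\begin{lemma}
\label{lem-similarity}
For each $\delta>0$ there are $K_1>1$ and $R\geq2$ with the following
property. For every $K_1$-quasiconformal embedding
$f:B(0,Rr)\to\reals^n$ with $f(0)=0$, there are $\lambda>0$ and
$A\in O(n)$ such that $|f(u)-\lambda Au|\leq\delta\lambda r$ for
$|u|\leq r$.
\end{lemma}
\pf We may take $r=1$ and $|f(e_1)|=1$. A sequence of counterexamples with
$K_1\to1$ and $R\to\infty$ would subconverge, uniformly on compact sets,
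to a similarity. This is a contradiction.\qed

Let $G$ act on the riemannian manifold $M$, which we embed smoothly and
isometrically in some $\reals^{n'}$ by Nash's theorem \cite{na}. Let
$H=L^2(G,\reals^{n'})$, with the orthogonal action
$(\gamma F)(g)=F(g\gamma)$. The {\bf orbit map}
$$\Phi:M\to H,\qquad \Phi(x)(g)=gx,$$
is continuous, injective, and equivariant. A direct integral of conformal
linear maps is conformal, and so $\Phi$ inherits the conclusion of Lemma
\ref{lem-similarity}, however large the group may be.

\begin{prop}
\label{prop-orbit}
For each $0<\delta<\frac1{100}$ there is a $K=K(n,\delta)>1$ such that the
following holds when $G$ acts by $K$-quasiconformal homeomorphisms. For
every compact $Z\subset M$ there is an $r_Z>0$ such that, for $x\in Z$ and
$r\leq r_Z$, there are $\lambda>0$ and a linear map $L:T_xM\to H$ with
$|Lu|=\lambda|u|$ and
\begin{align}
|\Phi(\exp_xu)-\Phi(x)-Lu|&\leq\delta\lambda r
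   &&\mbox{for }|u|\leq r,\label{eq-in}\\
|\Phi(y)-\Phi(x)|&\geq\lambda r/2
   &&\mbox{for }d(x,y)\geq r.\label{eq-out}
\end{align}
For $M=S^n\subset\reals^{n+1}$, there are $r_0,\eta_0>0$, depending only
on $n$ and $\delta$, such that we may take $r_Z=r_0$ whenever each element
of $G$ is uniformly within $\eta_0$ of an orthogonal map.
\end{prop}
\pf Take $K_1$ and $R$ from Lemma \ref{lem-similarity} for $\delta/3$, and
let $1<K<K_1$. We may assume that $Z$ is invariant. Choose $t>0$ so small
that, for all $p\in Z$:
\begin{itemize}
\item $\exp_p$ is a diffeomorphism on the ball of radius $t$, and
$K$-quasiconformal maps are $K_1$-quasiconformal in these coordinates;
\item $|\exp_pv-p-v|\leq\delta|v|/6$ for $|v|<t$;
\item $|q-p|\geq\frac23\min(d(p,q),t)$ for all $q\in M$.
\end{itemize}
By compactness, we can choose $r_Z<t/R$ such that
$gB(x,Rr_Z)\subset B(gx,t)$ for all $g\in G$ and $x\in Z$. In the case of
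the sphere, $t$ depends only on $n$ and $\delta$, and this inclusion holds
as soon as $r_0$ and $\eta_0$ are small.

Fix $x$ and $r$. Applying Lemma \ref{lem-similarity} to
$\exp_{gx}^{-1}\circ g\circ\exp_x$ gives a linear map
$L_g:T_xM\to\reals^{n'}$ with $|L_gu|=\lambda_g|u|$ such that
$$|g\exp_xu-gx-L_gu|\leq\tfrac23\delta\lambda_gr\qquad(|u|\leq r).$$
With $\delta$ in place of $\frac23\delta$, the same $L_g$ serves for all
group elements near $g$. After this change, we may take $g\mapsto L_g$ to
be a Borel function with finitely many values.

The boundary of $gB(x,r)$ is then at distance at least
$(1-\delta)\lambda_gr$ from $gx$. So this number is less than $t$, and the
ball of this radius about $gx$, being connected, lies in $gB(x,r)$. For
$d(x,y)\geq r$ it follows that
$$|gy-gx|\geq\tfrac23(1-\delta)\lambda_gr\geq\lambda_gr/2.$$
Set $(Lu)(g)=L_gu$ and $\lambda^2=\int_G\lambda_g^2\,dg$. Squaring the two
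inequalities and integrating over $G$ gives (\ref{eq-in}) and
(\ref{eq-out}).\qed

\begin{cor}
\label{cor-orbit}
The map $\Phi$ is a $(1-C\delta)$-bih\"older homeomorphism onto a locally
$4\delta$-flat set $E$. More precisely, let $x\in Z$ and
$$0<3\rho\leq\max_{d(x,y)\leq r_Z}|\Phi(y)-\Phi(x)|.$$
Then there is an $r\leq r_Z$ for which $2\rho\leq\lambda r\leq4\rho$, and
the plane $\Phi(x)+L(T_xM)$ approximates $E$ in $B(\Phi(x),\rho)$ with
error $4\delta\rho$. As $\rho\to0$, we have $r\to0$ uniformly on $Z$.
\end{cor}
\pf By (\ref{eq-out}), $\Phi^{-1}$ is continuous. The maximum of
$|\Phi(y)-\Phi(x)|$ over $d(x,y)\leq r$ is continuous in $r$, and by
(\ref{eq-in}) it lies between $(1-\delta)\lambda r$ and
$(1+\delta)\lambda r$. Choose $r$ to make it equal to $3\rho$. By
(\ref{eq-out}), $E\cap B(\Phi(x),\rho)\subset\Phi(B(x,r))$, and
(\ref{eq-in}) gives the approximation. For fixed $r$ the maximum is
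bounded below on $Z$, by compactness and injectivity. This gives the
uniformity in $x$.

Comparing (\ref{eq-in}) at the radii $r$ and $r/2$ shows that halving $r$
changes $\lambda$ by a factor between $1-C\delta$ and $1+C\delta$. For
$r_Z/2\leq r\leq r_Z$, $\lambda$ is bounded above and below on $Z$.
Finally, $|\Phi(y)-\Phi(x)|$ is within $\delta\lambda r$ of $\lambda r$
when $d(x,y)=r$. These three facts give the H\"older estimates.\qed

\subsection{Embedding by bump functions}

\begin{prop}
\label{prop-assouad}
For each $\delta>0$ and $0<\alpha<1$ there is an
$\epsilon=\epsilon(n,\delta,\alpha)>0$ with the following property. If a
compact group $G$ acts by isometries on a locally $\epsilon$-euclidean
space $X$, there is an equivariant $\alpha$-bih\"older homeomorphism
$\Phi$ from $X$ onto a locally $\delta$-flat subset of a Hilbert space on
which $G$ acts orthogonally.
\end{prop}
\pf Let $\tau\leq\min(\frac12,1-\alpha)$ be small and positive. Choose $J$
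with $\sum_{j>J}4^{-j\tau}\leq1$, and put $S=\sum_{j=0}^J4^{-j\tau}$. Then
$S\leq J+1$, and $S\to\infty$ as $\tau\to0$. Choose $\epsilon$ so that
$\epsilon'=30\cdot2^J\epsilon$ is at most $1/(100(J+1))$.

Let $\varrho(x)$ be the supremum of those $t\leq1$ for which the closed
ball of radius $t$ about $x$ is compact and every ball $B(y,r)$ with
$d(x,y)+r\leq t$ is $\epsilon$-euclidean. This function is positive,
invariant, and $1$-Lipschitz. For $k\geq0$, put $r_k=2^{-k}$ and
$X_k=\{\varrho>100r_k\}$. Choose a maximal $r_k/10$-separated subset $Y_k$
of $X_k$, and let $\mu_k$ be the average over $g\in G$ of the counting
measures of the sets $gY_k$. A chart centered at a point of $gY_k$ shows
that a ball of radius $5r_k$ contains at most $C$ points of that set. Such
a ball therefore has $\mu_k$-measure at most $C$.

Fix a smooth function $\beta$ with $\beta(t)=9-t^2$ for $0\leq t\leq2$ and
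$\beta(t)=0$ for $t\geq3$, and set
$$\Psi_k(x)=\beta(d(x,\cdot)/r_k)\in L^2(\mu_k),\qquad
\Phi(x)=\big(r_k^{1-\tau}\Psi_k(x)\big)_k\in\bigoplus_kL^2(\mu_k).$$
We have $|\Psi_k|\leq C$, and $\Psi_k$ is $C/r_k$-Lipschitz. So $\Phi$ is
continuous, and it is equivariant for the action by translation. If
$x\in X_k$, each $gY_k$ has a point within $r_k/10$ of $x$, and hence
\begin{equation}
\label{eq-far}
|\Psi_k(x')-\Psi_k(x)|\geq1\qquad\mbox{when }d(x,x')\geq4r_k.
\end{equation}

Fix $x$, and choose $m_0\geq J$ with $\varrho(x)>200r_{m_0-J}$. The same
$m_0$ serves near $x$. Let $m\geq m_0$ and $r=r_m$, and take a chart
$\phi$ on $B(x,10r_{m-J})$. By making $\phi$ constant on the pieces of a
fine finite Borel partition, we may assume that it is Borel, with both
errors at most $\epsilon'r$. For $m-J\leq k\leq m$, define
$\Theta_k:\reals^n\to L^2(\mu_k)$ by
$$\Theta_k(u)(y)=\beta(|u-\phi(y)|/r_k)\quad\mbox{for }y\in B(x,5r_k),$$
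and by $0$ for other $y$. Then $\|D\Theta_k\|\leq C/r_k$ and
$\|D^2\Theta_k\|\leq C/r_k^2$, and
$|\Psi_k-\Theta_k\circ\phi|\leq C\epsilon'r/r_k$ on $B(x,r)$.

If $|u|=1$, each $gY_k$ contains a point $y$ with
$|\phi(y)-r_ku|\leq r_k/2$. At this point the function $D\Theta_k(0)u$
takes the value $2\langle u,\phi(y)\rangle/r_k^2\geq1/r_k$. Hence
$|D\Theta_k(0)u|\geq1/r_k$. Let $L$ be the linear map whose components are
$r_k^{1-\tau}D\Theta_k(0)$ for $m-J\leq k\leq m$ and zero otherwise.
Writing $\ell_m=\sqrt S\,r_m^{1-\tau}$, we obtain
$$\ell_m|u|/r\leq|Lu|\leq C\ell_m|u|/r.$$

For $x'\in B(x,r)$, we estimate the components of
$\Phi(x')-\Phi(x)-L\phi(x')$. With $j=m-k$, the $k$th component is at most
$Cr^{1-\tau}$ times
$$2^{j/2}\quad(j<0),\qquad 2^{-j}+\epsilon'\quad(0\leq j\leq J),\qquad
2^{-j\tau}\quad(j>J).$$
These bounds come from the bound on $|\Psi_k|$, from Taylor's formula, and
from the Lipschitz bound, respectively. Their squares have sum at most
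$C$, so
\begin{equation}
\label{eq-linear}
|\Phi(x')-\Phi(x)-L\phi(x')|\leq CS^{-1/2}\ell_m.
\end{equation}

If $S$ is large, it follows that
$\ell_m/4\leq|\Phi(x')-\Phi(x)|\leq C\ell_m$ whenever
$r_m/2\leq d(x,x')<r_m$ and $m\geq m_0$. For $d(x,x')\geq r_{m_0}$,
(\ref{eq-far}) gives the lower bound $r_{m_0+2}^{1-\tau}$. Thus $\Phi$ is a
$(1-\tau)$-bih\"older embedding. Moreover, for all large $m$, locally
uniformly in $x$, only points of $B(x,r_m)$ are mapped into
$B(\Phi(x),\ell_m/4)$.

By (\ref{eq-linear}), the images of these points lie within
$CS^{-1/2}\ell_m$ of the plane $\Phi(x)+L(\reals^n)$. Conversely, if
$|Lu|<\ell_m/4$, then $|u|<r/4$, so $u$ is within $\epsilon'r$ of some
$\phi(x')$ with $x'\in B(x,r)$. Since $\epsilon'\leq S^{-1/2}$, the point
$\Phi(x)+Lu$ is within $CS^{-1/2}\ell_m$ of $\Phi(x')$. So $\Phi(X)$ is
$CS^{-1/2}$-flat in $B(\Phi(x),\rho)$ for
$\ell_m/8\leq\rho\leq\ell_m/4$. These intervals cover all small radii,
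and we finish by taking $\tau$ so small that $CS^{-1/2}\leq\delta$.\qed

\section{The main theorem}
\label{sec-main}
We now prove Theorem \ref{thm-flat} and then Theorem \ref{thm-main}.
Theorem \ref{thm-metric} follows at once from Theorem \ref{thm-flat} and
Proposition \ref{prop-assouad}, with the metric on $N$ induced from $H$.

Here is the plan. In Step 1 we choose an invariant, slowly varying unit of
length on $E$. In Step 2 we average the planes which approximate $E$ at
that scale, and obtain an invariant manifold. In Step 3 we compare the
manifolds belonging to successive scales, and in Step 4 we pass to the
limit. Step 5 identifies the resulting manifold with $M$ when $E$ is the
image of an orbit map. The proofs of the lemmas inside the argument end
with $\triangle$.

\step{1} A {\bf gauge} is an invariant $\delta$-Lipschitz function
$s:H\to[0,\infty)$, positive on $E$, with two further properties: for each
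$x\in E$, the set $E\cap\overline{B}(x,100s(x))$ is compact, and $E$ is
$\delta$-flat in $B(x,r)$ for all $r\leq100s(x)$. If $s$ is a gauge, so is
$s/2$.

There is a gauge smaller on $E$ than any given positive continuous
function $\eta$. To see this, let $\varrho(x)$ be the supremum of those
$t\leq1$ for which $E\cap\overline B(x,t)$ is compact and $E$ is
$\delta$-flat in every $B(y,r)$ with $y\in E$ and $|x-y|+r\leq t$. This
function is positive, invariant, and $1$-Lipschitz on $E$, and we may take
$$s(z)=\delta\inf_{x\in E}\Big(\min\big(\varrho(x),
\min_{g\in G}\eta(gx)\big)+|z-x|\Big).$$

Given a gauge, we call a plane through $x\in E$ {\bf admissible} at $x$ if
it approximates $E$ in $B(x,100s(x))$ with error $200\delta s(x)$. The
orthogonal projection onto a subspace $T$ is denoted by $\Pi_T$.

\begin{lemma}
\label{lem-planes}
Let $x+T$ and $y+T'$ be admissible at $x$ and $y$, where
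$|x-y|\leq10s(x)$. Then $\|\Pi_T-\Pi_{T'}\|\leq C\delta$.
\end{lemma}
\pf For a unit vector $v\in T'$, the point $y+s(x)v$ is within
$C\delta s(x)$ of $E$, and hence within $C\delta s(x)$ of $x+T$. The same
is true of $y$. So $v$ is within $C\delta$ of $T$, and Lemma
\ref{lem-angle} applies.\lqed

\step{2} This step is Weinstein's construction, applied to planes and with
weights which vary from point to point.

\begin{lemma}
\label{lem-onescale}
For each gauge $s$ there is an invariant smooth $n$-dimensional
submanifold $N(s)\subset H$ with the following properties.

{\rm (a)} Each point of $N(s)$ is within $C\delta s(x)$ of some $x\in E$.

{\rm (b)} Let $x+T$ be admissible at $x\in E$, and let $r=s(x)$. In the
cylinder $\{x+a+b: a\in T,\ b\in T^\perp,\ |a|<2r,\ |b|<2r\}$, the set
$N(s)$ is the graph $b=f(a)$ of a smooth map on $\{|a|<2r\}$ with
$$|f|/r+\|Df\|+r\|D^2f\|\leq C\delta.$$
\end{lemma}
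\pf Let $Y\subset E$ be maximal among the subsets whose distinct points
satisfy $|y-y'|\geq\min(s(y),s(y'))$. Choose an admissible plane $y+T_y$
at each $y\in Y$. Give $G\times Y$ the product of Haar measure and
counting measure, and for $i=(g,y)$ put
$$y_i=gy,\qquad \Pi_i=\Pi_{gT_y},\qquad
\theta_i(z)=\theta\big(|z-y_i|^2/s(y_i)^2\big).$$
Here $\theta:\reals\to[0,1]$ is a fixed smooth function, equal to $1$ on
$[0,25]$ and to $0$ on $[36,\infty)$. The plane $y_i+gT_y$ is admissible
at $y_i$. On the invariant open set $\Omega=\bigcup_{x\in E}B(x,3s(x))$,
define
$$w_i=\frac{\theta_i}{\int\theta_j\,dj},\qquad
\overline\Pi(z)=\int w_i(z)\Pi_i\,di,\qquad
V(z)=\int w_i(z)(I-\Pi_i)(z-y_i)\,di.$$
The vector $(I-\Pi_i)(z-y_i)$ is the gradient of half the squared distance
to the $i$th plane.

To examine these objects, fix $x$ and $T$ as in (b). Translate and rescale
so that $x=0$ and $s(x)=1$, write $\Pi=\Pi_T$ and $\Pi^\perp=I-\Pi$, and
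work in $B(0,3)$. If $\theta_i$ does not vanish identically there, then
$|y_i|\leq3+6(1+\delta|y_i|)$, so $|y_i|\leq10$. For each $g$, at most $C$
points of $gY$ satisfy this inequality, because their projections to $T$
are $\frac12$-separated. By maximality, one of them has $|y_i|<1$, and its
$\theta_i$ equals $1$ on $B(0,3)$. Thus
$$1\leq\int\theta_i\,di\leq C,\qquad
\int\big(\|Dw_i\|+\|D^2w_i\|\big)\,di\leq C.$$

The points $y\in Y$ which occur lie in the compact set
$G\cdot(E\cap\overline B(0,10))$, so they are finite in number. Since
$\Pi_i$ has finite rank, it is norm continuous in $g$. We may therefore
differentiate under the integrals, and $\overline\Pi$ and $V$ are smooth.
They are equivariant because Haar measure is invariant.

For the indices which occur, $|\Pi^\perp y_i|\leq C\delta$, and
$\|\Pi_i-\Pi\|\leq C\delta$ by Lemma \ref{lem-planes}. Since
$\int w_i\,di=1$, both $\overline\Pi(z)-\Pi$ and $V(z)-\Pi^\perp z$ have
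$C^2$ norm at most $C\delta$ on $B(0,3)$. By Lemma \ref{lem-round}, the
field of projections $Q=I-\round(\overline\Pi)$ is defined on $\Omega$, is
smooth and equivariant, and satisfies
$\|Q-\Pi^\perp\|_{C^2}\leq C\delta$ on $B(0,3)$. We define the invariant
set
$$N(s)=\{z\in\Omega: Q(z)V(z)=0\}.$$

The projection $\Pi^\perp$ is injective on the range of $Q(z)$. So in
$B(0,3)$, writing $z=a+b$, the set $N(s)$ is the zero set of
$$\Pi^\perp Q(z)V(z)=b+e(a,b),\qquad\|e\|_{C^2}\leq C\delta.$$
Every zero has $|b|\leq C\delta$, and is therefore within $C\delta$ of a
point of $E$ at which $s\geq\frac12$. This proves (a). For $|a|<2$, the
map $b\mapsto-e(a,b)$ is a contraction of the closed unit ball of
$T^\perp$, so it has a unique fixed point $f(a)$. By the implicit function
theorem $f$ is smooth, and differentiating $f=-e(a,f)$ twice gives the
bounds in (b). By (a), the cylinders in (b) cover $N(s)$, which is
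therefore a submanifold.\lqed

\step{3} Fix a gauge $s$, and put $s_k=2^{-k}s$ and $N_k=N(s_k)$.

\begin{lemma}
\label{lem-transition}
Each $z\in N_k$ has a unique nearest point $\pi_k(z)$ in $N_{k+1}$. The
map $\pi_k:N_k\to N_{k+1}$ is an equivariant diffeomorphism, and
\begin{equation}
\label{eq-move}
|\pi_k(z)-z|\leq C\delta s_k(z).
\end{equation}
If $x\in E$ and $z,z'\in N_k\cap B(x,s_k(x)/2)$, then
\begin{equation}
\label{eq-stretch}
(1-C\delta)|z-z'|\leq|\pi_k(z)-\pi_k(z')|\leq(1+C\delta)|z-z'|.
\end{equation}
\end{lemma}
\pf Fix $x\in E$, and normalize so that $x=0$ and $s_{k+1}(x)=1$. A plane
$T$ which approximates $E$ in $B(0,200)$ with error $200\delta$ is
admissible for both $s_k$ and $s_{k+1}$. In the cylinder $|a|,|b|<2$, the
manifolds $N_k$ and $N_{k+1}$ are therefore graphs over $T$ of maps $f_0$
and $f_1$ with $C^2$ norm at most $C\delta$.

Let $z=a+f_0(a)$ with $|a|<\frac32$. Its distance from $N_{k+1}$ is at most
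$C\delta$, so only points of the graph of $f_1$ compete to be nearest. The
function
$$u\mapsto\tfrac12|u-a|^2+\tfrac12|f_1(u)-f_0(a)|^2\qquad(|u|<2)$$
has hessian within $C\delta$ of the identity. It thus has a unique minimum
point $u(a)$, with $|u(a)-a|\leq C\delta$, determined by
$$u-a+Df_1(u)^*\big(f_1(u)-f_0(a)\big)=0.$$
The implicit function theorem shows that $u$ is smooth, with
$\|Du-I\|\leq C\delta$. Hence $\pi_k(z)-z$ is $C\delta$-Lipschitz as a
function of $a$, which gives (\ref{eq-stretch}). By Lemma
\ref{lem-onescale}(a), every point of $N_k$ is covered by this argument
for some $x$. So $\pi_k$ is a local diffeomorphism satisfying
(\ref{eq-move}). Uniqueness of the nearest point makes it equivariant.

If $\pi_k(z)=\pi_k(z')$, then $|z-z'|\leq C\delta s_k(z)$ by
(\ref{eq-move}) and the Lipschitz property of $s_k$. Then
(\ref{eq-stretch}) applies, and $z=z'$. Finally, for a suitable $x$, any
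given point of $N_{k+1}$ has the form $u_0+f_1(u_0)$ with
$|u_0|\leq C\delta$. The contraction $a\mapsto u_0+a-u(a)$ of the closed
unit disc has a fixed point, at which $u(a)=u_0$. So $\pi_k$ is onto.\lqed

\step{4} For $z\in N_0$, let $z_k=\pi_{k-1}\cdots\pi_0(z)$. By
(\ref{eq-move}),
$$|s(z_{k+1})-s(z_k)|\leq C\delta^22^{-k}s(z_k),$$
so all the $s(z_k)$ lie between $s(z)/2$ and $2s(z)$. The sequence $z_k$
therefore converges, locally uniformly in $z$, to a point $h(z)$, and
\begin{equation}
\label{eq-tail}
|h(z)-z_k|\leq C\delta2^{-k}s(z),\qquad s(z)/2\leq s(h(z))\leq2s(z).
\end{equation}
The map $h$ is continuous and equivariant. By Lemma \ref{lem-onescale}(a),
$h(z)$ is a limit of points of $E$ which all lie in one compact set
$E\cap\overline B(x,s(x))$. Hence $h(z)\in E$.

\begin{lemma}
The map $h:N_0\to E$ is a $(1-C\delta)$-bih\"older homeomorphism.
\end{lemma}
\pf Let $x\in E$. By Lemma \ref{lem-onescale}(b), $N_k$ contains a point
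within $C\delta s_k(x)$ of $x$. Let $z^{(k)}$ be its preimage in $N_0$.
Then $s(z^{(k)})\leq4s(x)$, so (\ref{eq-tail}) shows that
$h(z^{(k)})\to x$ and that the $z^{(k)}$ lie in the compact set
$N_0\cap\overline B(x,s(x))$. Thus $h$ is onto.

Now let $x=h(z)$ and $\sigma=s(x)$, and suppose that $z'\in N_0$ satisfies
$0<|z-z'|\leq\sigma/10$. Put $d_k=|z_k-z'_k|$. As long as
$d_k\leq2^{-k}\sigma/4$, both $z_k$ and $z_k'$ lie in $B(x,s_k(x)/2)$. By
(\ref{eq-stretch}), $d_{k+1}/d_k$ is then within $C\delta$ of $1$. So there
is a first $m\geq1$ with $d_m>2^{-m}\sigma/4$, and for this $m$ we have
$$d_m\leq2^{-m}\sigma,\qquad
(1+C\delta)^{-m}d_m\leq|z-z'|\leq(1-C\delta)^{-m}d_m.$$
By (\ref{eq-tail}), $|h(z)-h(z')|$ differs from $d_m$ by at most
$C\delta2^{-m}\sigma$, so it lies between $2^{-m-3}\sigma$ and
$2^{-m+1}\sigma$. With $t=|z-z'|/\sigma$ and $t'=|h(z)-h(z')|/\sigma$,
eliminating $m$ gives
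$$t'\leq Ct^{1-C\delta},\qquad t\leq C(t')^{1-C\delta}.$$
Lastly, (\ref{eq-tail}) with $k=0$ shows that $|z-z'|\leq\sigma/10$
whenever $|h(z)-h(z')|\leq\sigma/20$. So $h$ is injective, and the
H\"older estimate holds for its inverse as well.\lqed

This proves Theorem \ref{thm-flat}, with $N=N(s)$ for any gauge $s$.\qed

\step{5} We turn to Theorem \ref{thm-main}. Take $\delta$ small in terms of
$n$ and $\alpha$, take $K$ from Proposition \ref{prop-orbit}, and let
$E=\Phi(M)$. Steps 1--4 apply with $4\delta$ in place of $\delta$. They
give an equivariant homeomorphism $h^{-1}\Phi$ from $M$ to the smooth
$G$-manifold $N=N(s)$. It remains to find a diffeomorphism from $N$ back
to $M$.

For $p=\Phi(x)$, apply Corollary \ref{cor-orbit} with $\rho=100s(p)$. We
obtain $r_p$, $\lambda_p$, and $L_p$ with
$200s(p)\leq\lambda_pr_p\leq400s(p)$, and the plane $p+T_p$, where
$T_p=L_p(T_xM)$, is admissible at $p$. Let $\nu$ be the normal retraction
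of a tubular neighborhood of $M$ in $\reals^{n'}$. We choose the gauge so
small that the corollary applies at every $p$, that $r_p<\eta(x)$, and
that:
\begin{itemize}
\item $|\exp_xu-x-u|\leq\delta r_p$ for $|u|\leq r_p$;
\item on the euclidean ball of radius $r_p$ about $x$, $\nu$ is defined
and $\|D\nu-D\nu(x)\|\leq\delta$;
\item $d(x,y)\leq2|x-y|$ for the points $y\in M$ in that ball.
\end{itemize}

Consider the affine map
$$A_p:H\to\reals^{n'},\qquad A_p(z)=x+\lambda_p^{-2}L_p^*(z-p).$$
Its linear part has norm $1/\lambda_p$, inverts $L_p$, and vanishes on
$T_p^\perp$. By (\ref{eq-in}) and (\ref{eq-out}),
$$|A_p-\Phi^{-1}|\leq2\delta r_p\leq C\delta s(p)/\lambda_p
\qquad\mbox{on }E\cap B(p,100s(p)).$$

Let $p'\in E$ with $|p'-p|\leq10s(p)$, and put
$\mu=1/\lambda_p+1/\lambda_{p'}$. The map $A_p-A_{p'}$ is $\mu$-Lipschitz,
and it is at most $C\delta\mu s(p)$ on $E\cap B(p,50s(p))$. The same bound
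therefore holds on $(p+T_p)\cap B(p,40s(p))$, so the linear part of this
map has norm at most $C\delta\mu$ on $T_p$. By Lemma \ref{lem-planes} this
is also true on $T_p^\perp$. In particular
$|1/\lambda_p-1/\lambda_{p'}|\leq C\delta\mu$, and so
$\mu\leq3/\lambda_p$.

Write $\theta_y$ for the function of Step 2 with index $(1,y)$, and let
$$F=\sum_{y\in Y}\theta_yA_y\Big/\sum_{y\in Y}\theta_y
\qquad\mbox{on }\Omega.$$
The preceding estimates show that, on $B(p,3s(p))$,
$$|F-A_p|\leq C\delta s(p)/\lambda_p,\qquad
\|DF-DA_p\|\leq C\delta/\lambda_p.$$
So $F$ maps this ball into the euclidean ball of radius $r_p$ about $x$.
Since $D\nu(x)DA_p=DA_p$, the derivative of $\nu\circ F$ is also within
$C\delta/\lambda_p$ of $DA_p$. Let $\chi:N\to M$ be the restriction of
$\nu\circ F$. In the graph coordinate $a$ of Lemma \ref{lem-onescale}(b),
which ranges over a convex disc, $D\chi$ is within $C\delta/\lambda_p$ of
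a fixed linear map which multiplies lengths by $1/\lambda_p$. Thus $\chi$
is a local diffeomorphism, and it is injective on $N\cap B(p,2s(p))$.

Set $\psi=\chi h^{-1}\Phi$. Since $|h^{-1}(p)-p|\leq C\delta s(p)$, we
have $d(\psi(x),x)\leq C\delta r_p<\eta(x)$. Then (\ref{eq-in}) gives
\begin{equation}
\label{eq-back}
|\Phi(\psi(x))-\Phi(x)|\leq C\delta s(\Phi(x)).
\end{equation}
If $\psi(x)=\psi(x')$, it follows that $h^{-1}\Phi(x)$ and
$h^{-1}\Phi(x')$ both lie in $B(p,2s(p))$, so $x=x'$. If
$\psi(x_j)\to y$, then by (\ref{eq-back}) the points $\Phi(x_j)$ eventually
lie in the compact set $E\cap\overline B(\Phi(y),s(\Phi(y)))$, so $y$ is
in the image of $\psi$. The image is thus closed as well as open, and so
it is all of $M$.

Therefore $\chi$ is a diffeomorphism, and $\psi$ is a
$(1-C\delta)$-bih\"older homeomorphism. Each map
$\psi g\psi^{-1}=\chi\circ(g|_N)\circ\chi^{-1}$ is smooth, and it
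preserves the metric transported from $N$. This completes the proof of
Theorem \ref{thm-main}.\qed

\section{Actions on spheres}
\label{sec-sphere}
To linearize an action, we must start the construction at a scale which is
independent of the group. This requires a normalization.

\subsection{Normalization by a M\"obius transformation}
The proof of the next lemma is a coarse version of a circumcenter argument
familiar from the fixed point theory of uniformly Lipschitz maps (see
\cite{gk}). Distances between maps of $S^n$ are uniform distances.

\begin{lemma}
\label{lem-normalize}
For each $\eta>0$ there is a $K=K(n,\eta)>1$ with the following property.
An action of a compact group on $S^n$ by $K$-quasiconformal homeomorphisms
can be conjugated by a M\"obius transformation so that each element is at
distance less than $\eta$ from $O(n+1)$.
\end{lemma}
\pf We write $o(1)$ for a quantity bounded by a function of $n$ and $K$
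which tends to $0$ as $K\to1$. By the two facts quoted before Lemma
\ref{lem-similarity}, every $K$-quasiconformal homeomorphism of $S^n$ has
the form $m\circ f$, with $m$ a M\"obius transformation and $f$ within
$o(1)$ of the identity.

The M\"obius group acts on the hyperbolic ball, and $O(n+1)$ is the
isotropy group of $0$. For each point $p$ of the ball, choose $m_p$ with
$m_p(0)=p$. For each $g\in G$ we can then choose a point $g*p$ such that
$$g\,m_p=m_{g*p}\,f_{g,p},\qquad
f_{g,p}\mbox{ within }o(1)\mbox{ of }O(n+1).$$
These maps satisfy
$$m_{g*(g'*p)}^{-1}m_{(gg')*p}=f_{g,g'*p}f_{g',p}f_{gg',p}^{-1},\qquad
m_{g*p}^{-1}m_{g*q}=f_{g,p}(m_p^{-1}m_q)f_{g,q}^{-1}.$$
When $d(p,q)\leq1$, the map $m_p^{-1}m_q$ lies in a fixed compact set. It
follows that, for some positive $\tau=o(1)$,
$$d\big(g*(g'*p),(gg')*p\big)\leq\tau,\qquad
d(g*p,g*q)\leq(1+\tau)d(p,q)+\tau.$$
For the second inequality, we first obtain the bound $d(p,q)+\tau$ when
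$d(p,q)\leq1$, and then subdivide a geodesic.

For fixed $p$, the maps $m_{g*p}=g\,m_pf_{g,p}^{-1}$ keep three fixed, well
separated points uniformly apart, because $G$ is compact. So they form a
relatively compact set, and $R(p)=\sup_gd(p,g*p)$ is finite. Let $c$ be
the center of the smallest closed ball containing all the $g*p$, and let
$R_c\leq R(p)$ be its radius. Uniform convexity of the squared distance
gives
$$\sup_{g'}d(q,g'*p)^2\geq R_c^2+d(q,c)^2\qquad\mbox{for every }q.$$
On the other hand, the two inequalities above give
$d(g*c,g'*p)\leq(1+\tau)R_c+2\tau$. Taking $q=g*c$, we find that
$R(c)\leq\sqrt{6\tau}\,(R(p)+1)$ if $\tau\leq1$. Hence $\inf R=o(1)$. For a
point $p$ with $R(p)=o(1)$, every map
$m_p^{-1}g\,m_p=(m_p^{-1}m_{g*p})f_{g,p}$ is within $o(1)$ of
$O(n+1)$.\qed

\subsection{Linearization}
\noindent{\bf Proof of Theorem \ref{thm-sphere}.}
Fix a small $\delta$, and let $r_0\leq1$ and $\eta_0$ be as in Proposition
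\ref{prop-orbit}. Put
$$s=\min(\delta,r_0)/1000,\qquad\eta=\min(\eta_0,\delta s).$$
Choose $K$ to satisfy both that proposition and Lemma \ref{lem-normalize},
and conjugate as in the lemma. Each $g$ is then at distance less than
$\eta$ from an orthogonal map $O_g$. As before, we may take $g\mapsto O_g$
to be Borel with finitely many values. The formula $(Uv)(g)=O_gv$ defines
a linear isometric embedding $U:\reals^{n+1}\to H$, and
$|\Phi-U|\leq\eta$ on $S^n$.

By Corollary \ref{cor-orbit}, the constant $s$ is a gauge for the
$4\delta$-flat set $E=\Phi(S^n)$. Let $h:N\to E$ be the resulting
homeomorphism. Since $s^2\leq\delta s/1000$ and $\eta\leq\delta s$, the
plane $\Phi(x)+U(x^\perp)$ is admissible at $\Phi(x)$.

The subspace $W=U(\reals^{n+1})$ is almost invariant: for $x\in S^n$, both
$gUx$ and $U(gx)$ are within $\eta$ of $\Phi(gx)$. Thus
$\|\Pi_{gW}-\Pi_W\|\leq2\eta$, by Lemma \ref{lem-angle}. We average
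projections once more. By Lemma \ref{lem-round},
$P=\round(\int_G\Pi_{gW}\,dg)$ is the orthogonal projection onto an
invariant subspace $\overline W$ of dimension $n+1$, and
$\|P-\Pi_W\|\leq4\eta$.

The formula $\chi(z)=Pz/|Pz|$ defines a smooth equivariant map from a
neighborhood of $N$ to the unit sphere of $\overline W$. On
$B(\Phi(x),3s)$, its derivative is within $C\delta$ of the projection onto
$U(x^\perp)$. By Lemma \ref{lem-onescale}(b), $\chi$ is therefore an
injective immersion on $N\cap B(\Phi(x),2s)$. It moves points of $N$ by at
most $C\delta s$, so it is injective on all of $N$. Since $N$ is compact,
$\chi$ is a diffeomorphism from $N$ onto the sphere. The map
$\chi h^{-1}\Phi$ is the required conjugacy.\qed

\section{Final remarks}
\label{sec-final}

\subsection{Can the conjugacy be bilipschitz?}
The exponent $\alpha=1$ cannot be reached in Theorem \ref{thm-main}, even
for bilipschitz involutions of the plane. Define $f$ on the upper half
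plane by $\log f'(w)=c\sum_{j\geq0}e^{i2^jw}$, with $c>0$ small. Then
$\kappa=\sup2\,{\rm Im}\,w\,|f''/f'|$ tends to $0$ with $c$. When
$\kappa<1$, the criterion of Becker and Pommerenke \cite{bp} says that
$f(\bar w)=f(w)+(\bar w-w)f'(w)$ extends $f$ to a quasiconformal
homeomorphism of the plane. Differentiating this formula shows that the
quasiconformal involution $f(w)\mapsto f(\bar w)$ has derivative bounded
almost everywhere by $(1-\kappa)^{-1}$. So it is bilipschitz with that
constant.

By the high indices theorem of Hardy and Littlewood, the series for
$\log f'$ has no finite vertical limits. A rectifiable arc in $f(\reals)$
would produce such limits, by the theorem of F. and M. Riesz. Hence the
fixed curve contains no rectifiable arc, and no locally bilipschitz map
can make it smooth.

Curves of this kind underlie the quasiconformal groups of Tukia \cite{tu}
and McKemie \cite{mc} which are not quasiconformally conjugate to M\"obius
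groups. Those of McKemie have dilatation arbitrarily close to $1$.

\subsection{Large distortion}
\label{subsec-large}
Some bound on $K$ is necessary. For $n\geq4$, Giffen \cite{gi} constructed
smooth cyclic actions on $S^n$ whose fixed sets are knotted spheres of
codimension two. These are not conjugate to orthogonal actions. Their
cones are bilipschitz actions on $\reals^{n+1}$ whose fixed sets are not
locally flat at the origin, so these are not conjugate to smooth actions.
In dimension three, our method says nothing about large $K$, because the
image of the orbit map need no longer be flat. We also do not know whether
the threshold in Corollary \ref{cor-lip}(i) can be taken independent of
$n$.

\subsection{Other ways of smoothing}
Geometric flows also give smoothings which respect symmetries. Hershkovits
\cite{he} has studied the mean curvature flow of flat sets in
finite-dimensional euclidean spaces, and Burkhardt-Guim \cite{bg} the
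Ricci flow starting from a continuous metric. The latter should give
another route to Corollary \ref{cor-lip}(ii) for compact manifolds. We
have not pursued these approaches. Averaging has the advantage that it
works in a Hilbert space, and this is what makes $K$ independent of the
group.

\appendix
\section{Appendix: Comparison and rounding of projections}
Both lemmas below can be found in the Appendix of \cite{we}. The rounding
of almost projections goes back further; see the references given there.

\begin{lemma}
\label{lem-angle}
Let $T$ and $T'$ be subspaces of $H$ of the same finite dimension. If
every unit vector of $T'$ is within $\eta$ of $T$, then
$\|\Pi_T-\Pi_{T'}\|\leq\eta$.
\end{lemma}
\pf The maps $\Pi_T:T'\to T$ and $\Pi_{T'}:T\to T'$ are adjoint, so they
have the same smallest singular value. Thus every unit vector of $T$ is
also within $\eta$ of $T'$. In the identity
$\Pi_T-\Pi_{T'}=\Pi_T(I-\Pi_{T'})-(I-\Pi_T)\Pi_{T'}$, each term therefore
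has norm at most $\eta$. The two terms are supported on orthogonal
subspaces and have orthogonal ranges.\qed

\begin{lemma}
\label{lem-round}
Let $\Pi$ be an orthogonal projection of finite rank. For self-adjoint $A$
with $\|A-\Pi\|<\frac14$, the operator
$$\round(A)=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta I-A)^{-1}\,d\zeta$$
is an orthogonal projection with the same rank as $\Pi$, and
$\|\round(A)-\Pi\|\leq2\|A-\Pi\|$. The map $\round$ commutes with
orthogonal conjugation. It is smooth, and its first two derivatives are
bounded by absolute constants.
\end{lemma}
\pf The spectrum of $A$ lies within $\|A-\Pi\|$ of $\{0,1\}$, and
$\round(A)$ is the spectral projection for the part near $1$. Thus
$\|\round(A)-A\|\leq\|A-\Pi\|$, which gives the estimate. Projections at
distance less than $1$ have the same rank. The resolvent has norm at most
$4$ on the contour, so the remaining assertions follow from the formula
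and from differentiation under the integral.\qed

\end{document}
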